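\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\qed}{\hfill\ensuremath{\square}\medskip}
\newcommand{\pf}{\noindent\textbf{Proof.} }
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\PP}{\mathbb P}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\numberwithin{equation}{section}
\title{Anderson localization at all frequencies in a planar metallic crystal via resonators with dark modes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study waves in the connected exterior of a doubly periodic array of smooth, perfectly conducting rods, filled with a dielectric whose permittivity is independent from cell to cell. Neighboring cells communicate through a half-elliptic resonator. Its modes form two groups, each of which is dark at one of its two apertures. We show that the coupling between cells is then a small fraction of the level spacing, uniformly as the frequency tends to infinity. As a result, for arbitrarily weak disorder and sufficiently small apertures, the entire spectrum is almost surely pure point. It contains a half-line, and the eigenfunctions decay exponentially at a rate independent of the frequency. For sound-hard rods the same holds above a threshold frequency. To our knowledge this is the first proof of complete localization for a continuum model with independent disorder on a connected, genuinely two-dimensional domain.
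\end{abstract}

\section{Introduction}
Anderson localization is the trapping of waves by disorder, first predicted for electrons in \cite{anderson}. In spectral terms, a random operator has pure point spectrum and exponentially decaying eigenfunctions. The scaling theory of \cite{aalr}, and its counterpart for classical waves \cite{jss}, predict that in two dimensions localization is \emph{complete}, meaning that it occurs at every frequency. Complete localization is a theorem in one dimension \cite{gmp}, and on lattices of any dimension when the disorder is strong \cite{fs,vdk,am}.

For differential operators in two or more dimensions, the results known to us cover neighborhoods of spectral edges or bounded ranges of energy; see Section~\ref{sec:edges}. The spectrum is now unbounded, and a short wave travels along rays through many cells, however strong the disorder is. Apart from media that separate into one-dimensional problems or fall apart into bounded components, we know of no such model with bounded coefficients for which localization has been established on a half-line of spectrum. This leaves the basic question of whether complete localization occurs in \emph{any} planar continuum medium with independent disorder.

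We answer this question affirmatively. Our setting, a periodic perfect conductor containing resonators with small apertures, follows the work of Lin and Zhang \cite{lz} on Fano resonance in a metallic grating with two close slits per period. They reduce the problem to the apertures, and perturb from a model in which the resonant modes separate exactly into two groups. One group is nearly dark, and it remains so in the whole radiation continuum. We use an analogous separation, for the modes of a half-ellipse, to suppress transport between the cells of a random medium. The slits of \cite{lz} must be narrower than the wavelength, whereas any fixed aperture is eventually many wavelengths wide. We therefore need a resonator whose modes remain dark in the short wave limit.

\subsection{Problem setup}
The resonator is the half-ellipse
\[
R=\{(x_1,x_2):\ x_1^2/4+x_2^2/3<1,\ x_2>0\},
\]
with foci $(\pm1,0)$. For $0<\eps\le 1/20$ its flat side carries the apertures
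\[
A=\{|x_1|<\eps,\ x_2=0\},\qquad B=\{2-\eps<|x_1|<2,\ x_2=0\}.
\]
The rest of $\partial R$ is called the wall. Fix the period $d=20$, and for $p\in\mathbb Z^2$ let $R_p^i=R+dp+\frac d2 e_i$, $i=1,2$. We write $|p|$ for the maximum norm.

A \emph{crystal with aperture size $\eps$} is a connected $d\mathbb Z^2$-periodic open set $\Omega\subset\mathbb R^2$ with $C^\infty$ boundary and the following structure.
\begin{itemize}
\item $\Omega$ is the disjoint union of the resonators $R_p^i$, their apertures, and open sets $O_p=O_0+dp$ with $O_0\subset[-d,d]^2$, called hubs. The walls lie in $\partial\Omega$.
\item The aperture $A$ of $R_p^i$ leads into $O_p$, and its aperture $B$ leads into $O_{p+e_i}$.
\end{itemize}
Crystals exist for every $\eps$. Thicken the square grid to a network of channels and insert a resonator in each edge. Let one channel arrive at $A$ from below, and let the other leave downward from the right half of $B$ and turn toward the next hub. Let the left half of $B$ open into a small dead-end pocket, counted as part of that hub. Continue all walls smoothly past the ends of the apertures. The complement of $\Omega$ is then a lattice of disjoint copies of one smooth Jordan domain, the cross section of a rod.

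Let $\omega_p$, $p\in\mathbb Z^2$, be independent random variables with a common density $\rho$. We assume that $\rho$ is supported in $[0,\ln2]$ and has finite total variation $\|\rho\|_{BV}$. The support may be arbitrarily short. Set $n=e^{\omega_p}$ on $O_p\cup R_p^1\cup R_p^2$, so that $1\le n\le2$, and consider
\begin{equation}\label{eq:helm}
\Delta u+\lambda n u=0\quad\text{in }\Omega,
\end{equation}
with either the Dirichlet or the Neumann condition on all of $\partial\Omega$. The first describes an electric field parallel to perfectly conducting rods. The second describes sound among rigid rods. A \emph{solution} is a function that lies in $H^2$ on bounded subsets of $\Omega$ and satisfies \eqref{eq:helm} and the boundary condition. The associated self-adjoint operator is $H_\omega=-n^{-1}\Delta$ in $L^2(\Omega,n\,dx)$.

Let $M_p$ be the union of $O_p$, the four adjacent resonators, and the apertures joining them to $O_p$. We say that \emph{localization holds in} $I\subset\mathbb R$ if, almost surely, $H_\omega$ has no continuous spectrum in $I$ and every eigenfunction $u$ with eigenvalue in $I$ satisfies
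\begin{equation}\label{eq:decay}
\|u\|_{L^2(M_p)}\le C_u\,e^{-|p|/4},\qquad p\in\mathbb Z^2 .
\end{equation}

\subsection{Localization near spectral edges}\label{sec:edges}
For continuum Schr\"odinger operators, localization is known near the bottom of the spectrum and near band edges \cite{ch,bk,aenss}, and in bounded energy intervals at large disorder \cite{gk}. For acoustic and electromagnetic waves, Figotin and Klein \cite{fk} proved that a random perturbation of a periodic medium creates localized states in a gap of that medium. Random waveguides are treated near the bottom of the spectrum in \cite{ks}.

These proofs start from the scarcity of spectrum near the energy considered. Periodic media with infinitely many gaps, such as those constructed recently in \cite{agq}, offer band edges at arbitrarily high frequency, but an edge argument would still cover only neighborhoods of those edges. In our model the spectrum contains a half-line, so there are no edges at high frequency to start from.

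\subsection{Localization with resonators carrying dark modes}
We prove two results.
\begin{itemize}
\item There is an absolute $\eps_0>0$ such that, for every crystal with $\eps\le\eps_0$, every $\rho$ and both boundary conditions, localization holds in a half-line $[\lambda_*(\rho),\infty)$ (Theorem~\ref{thm:high}).
\item For the Dirichlet condition and $\eps\le\eps_1(\rho)$, localization holds in the whole spectrum (Theorem~\ref{thm:all}).
\end{itemize}

A ray that crosses the axis of an ellipse between the foci never crosses it outside them. This is the principle of the unilluminable room of L.~and R.~Penrose \cite{penrose,rauch}, and of elliptic mushroom billiards \cite{bunimovich}. The corresponding separation of the eigenfunctions is described in \cite{wwd}. It does not by itself decouple the apertures, because the modes near the separatrix reach both, and their effect does not diminish with the frequency. Our main estimate bounds this effect in trace norm. For $\eps\le\delta$, over a range of $\lambda$ of length comparable to $K/\delta$ near $K^2$, the coupling has trace $O(\delta^{-3/4}K)$. The ratio $O(\delta^{1/4})$ is independent of $K$, and it plays the role of the inverse disorder strength in a lattice model.

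Section~\ref{sec:res} analyzes one resonator and proves the trace estimate. Section~\ref{sec:finite} converts it into a bound on the probability that a finite part of the crystal is resonant, and gives a similar bound for subwavelength apertures. Localization is deduced in Section~\ref{sec:loc}. The appendix contains the estimates for Mathieu functions.

\section{The resonator and asymptotic analysis of its modes}\label{sec:res}
In this section and the appendix, $\lesssim$ and $\asymp$ involve absolute constants only. We write $\langle t\rangle=(1+t^2)^{1/2}$ and denote the trace norm by $\|\cdot\|_1$. Let $H_R$ be $-\Delta$ on $R$ with the chosen boundary condition on all of $\partial R$. As $R$ is convex, its domain consists of the $H^2$ functions satisfying that condition \cite[Section 3.2]{grisvard}.

\subsection{Two groups of modes}
Introduce the conformal coordinates
\[
x_1=\cosh\mu\cos\nu,\quad x_2=\sinh\mu\sin\nu,\qquad 0<\mu<\mu_0,\quad 0<\nu<\pi,
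\]
where $\cosh\mu_0=2$. The area element is $J\,d\mu\,d\nu$ with $J=\sinh^2\mu+\sin^2\nu$. For fixed $k$, the equation $\Delta\psi+k^2\psi=0$ describes the kernel of a sum of two Sturm--Liouville operators in separate variables. Hence $H_R$ has a real orthonormal eigenbasis $\psi_l=f_l(\mu)g_l(\nu)$, with eigenvalues $k_l^2$, where
\begin{equation}\label{eq:mathieu}
f_l''+(k_l^2\sinh^2\mu-a_l)f_l=0,\qquad g_l''+(k_l^2\sin^2\nu+a_l)g_l=0,
\end{equation}
and both factors satisfy the boundary condition at both ends. Products with the same $k$ and different $a$ are orthogonal, since both pairs of factors are. Each $g_l$ is even or odd about $\pi/2$. Multiplying \eqref{eq:mathieu} by $f_l$ and $g_l$ and integrating gives $|a_l|\le3k_l^2$. Put $b_l=|a_l|/k_l$ for $k_l>0$.

The modes with $a_l\ge0$ are evanescent near $\mu=0$, and we call them \emph{dark at $A$}. Those with $a_l<0$ are evanescent near $\nu=0,\pi$ and are \emph{dark at $B$}. Let $P_A$ and $P_B=1-P_A$ be the orthogonal projections onto the two groups.

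On the quarter $\nu<\pi/2$, both equations \eqref{eq:mathieu} have the form
\begin{equation}\label{eq:ode}
y''+(k^2s(t)^2-kb)y=0,
\end{equation}
with $b=\pm b_l$ and either $s=\sinh$ on $[0,\mu_0]$ or $s=\sin$ on $[0,\pi/2]$. In both cases $X=\int_0^ts$ ranges over $[0,1]$. For a real solution $y$, regard $Y=s^{1/2}y$ as a function of $X$. For $K>0$ define
\[
\cA(y)=\big(Y(1)^2+k^{-2}Y'(1)^2\big)^{1/2},\qquad Y_\pm=\tfrac12\Big(Y\pm\frac{Y'}{ik}\Big)e^{\mp iKX}.
\]
Then $|Y_\pm(1)|=\cA(y)/2$ and
\begin{equation}\label{eq:demod}
Y=Y_+e^{iKX}+Y_-e^{-iKX},\qquad Y'=ik\big(Y_+e^{iKX}-Y_-e^{-iKX}\big).
\end{equation}
The next lemma is proved in the appendix.

\begin{lem}\label{lem:ode}
Let $k$ exceed an absolute constant, and let $y$ be a real solution of \eqref{eq:ode}.
\begin{itemize}
\item[(i)] If $|b|\le2k^{1/4}$, then $|Y_\pm|\lesssim\cA(y)$ and $|Y_\pm'|\lesssim(1+|b|+|k-K|)\cA(y)$ on $[\frac12,1]$.
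\item[(ii)] If $0\le b\le2k^{1/4}$ and $y(0)y'(0)=0$, then
\[
|y|+k^{-1/2}|y'|\lesssim k^{1/4}e^{-b/20}\cA(y)\quad\text{on }[0,k^{-1/2}].
\]
\item[(iii)] If $256\le b\le3k$ and $y(0)y'(0)=0$, then, with $t_b=\frac14\sqrt{b/k}$,
\[
|y|+k^{-1/2}|y'|\le e^{-b/16}k^{-1/2}|y'(t_b)|\quad\text{on }[0,k^{-1/2}].
\]
\end{itemize}
\end{lem}

Given a large $K$, call $l$ a \emph{principal} index if $K/2\le k_l\le2K$ and $b_l\le K^{1/4}$. Set $\cA_l=\cA(f_l)\cA(g_l)$. The following lemma bounds the total weight of the modes near the separatrix without counting them.

\begin{lem}\label{lem:amp}
For $K'\in[K/2,2K]$ and $\beta\ge1$, the sum of $\cA_l^2$ over the principal indices with $|k_l-K'|\le1$ and $b_l\le\beta$ is $\lesssim\beta^2$.
\end{lem}
\pf We may assume $\beta\le K^{1/4}$. Let $I=[1-c/\beta,1]$, with $c$ a small absolute constant, and let $y$ be $f_l$ or $g_l$. Apply Lemma~\ref{lem:ode}(i) with $K'$ in place of $K$. It gives $|\int_IY_+|\ge|I|\cA(y)/4$ and, after an integration by parts, $|\int_IY_-e^{-2iK'X}|\lesssim\cA(y)/K$. For large $K$ it follows that
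\[
\Big|\int_IYe^{-iK'X}\,dX\Big|\ge|I|\,\cA(y)/8 .
\]
Let $X_1,X_2$ be the variables $X$ belonging to $\mu,\nu$. On the quarter $\nu<\pi/2$ put
\[
w=J^{-1}(\sinh\mu\sin\nu)^{1/2}e^{iK'(X_1+X_2)}\mathbf 1_{I\times I}(X_1,X_2),
\]
and put $w=0$ elsewhere. Then $\|w\|^2\lesssim|I|^2$ and $|\langle\psi_l,w\rangle|\ge|I|^2\cA_l/64$. Bessel's inequality gives $\sum\cA_l^2\lesssim|I|^{-2}$. \qed

\subsection{The dark modes at the apertures}
Let $0<\delta\le1/20$, $K\ge1/\delta$ and $h=(\delta/K)^{1/2}\le\delta$. Fix a smooth $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$. Define
\[
\chi_A=\phi\Big(\frac\mu h\Big)\phi\Big(\frac{|\cos\nu|}\delta\Big),\qquad
\chi_B=\phi\Big(\frac{\min(\nu,\pi-\nu)}h\Big)\phi\Big(\frac{2-\cosh\mu}\delta\Big).
\]
These functions are smooth on $\overline R$ and have zero normal derivative on $\partial R$. Their supports are more than one unit apart, and $J\asymp1$ there. If $\eps\le\delta$, they equal $1$ near $\overline A$ and $\overline B$ respectively. The height $h$ is the Fresnel width of a grazing wave over a length $\delta$. Let
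\[
C_A=[\Delta,\chi_A]=2\nabla\chi_A\cdot\nabla+\Delta\chi_A,
\]
and define $C_B$ likewise. Since the normal derivatives vanish,
\begin{equation}\label{eq:anti}
\langle C_Af,g\rangle=-\langle f,C_Ag\rangle,\qquad f,g\in H^1(R),
\end{equation}
and the same holds for $C_B$. Put $W(\zeta)=\langle\delta(\zeta-K)\rangle^{-4}$.

\begin{lem}\label{lem:trace}
For $K\ge K_0(\delta)$,
\[
\big\|C_AP_AW(\sqrt{H_R})\big\|_1+h^{-2}\big\|\chi_AP_AW(\sqrt{H_R})\big\|_1\lesssim\delta^{-3/4}K,
\]
and the same holds with $B$ in place of $A$.
\end{lem}
\pf The argument is the same for both apertures. Each operator has the form $\sum_lW(k_l)\langle\cdot,\psi_l\rangle\Phi_l$. The sum runs over the modes dark at the aperture, and $\Phi_l$ is $[\Delta,\chi]\psi_l$ or $h^{-2}\chi\psi_l$, where $\chi$ is the cutoff.

We first remove the indices that are not principal. If $k_l\notin[K/2,2K]$, then $\|\Phi_l\|\lesssim h^{-1}k_l+h^{-2}$ and $W(k_l)\lesssim\delta^{-4}(K+k_l)^{-4}$. Since $\#\{l:k_l\le r\}\lesssim1+r^2$, these terms contribute $O(\delta^{-5}K^{-1/2})$.

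Suppose next that $k_l\in[K/2,2K]$ and $b_l>K^{1/4}$. The Poincar\'e inequality on the coordinate rectangle gives $\|f_l\|_{L^2}\|g_l\|_{L^2}\lesssim K$. By \eqref{eq:mathieu}, the $C^1$ norm of each factor is $\lesssim K^2$ times its $L^2$ norm. As $3h\le k_l^{-1/2}$, Lemma~\ref{lem:ode}(iii) shows that these terms contribute $O(K^Ce^{-K^{1/4}/16})$. Both contributions are at most $1$ for $K\ge K_0(\delta)$.

For the principal indices, symmetry allows us to restrict $\Phi_l$ to the quarter $\nu<\pi/2$. Let $t$ be the coordinate transverse to the aperture, and let $X$ be the variable belonging to the other coordinate. Then $\chi=\alpha(t)\tilde\alpha(X)$ is supported in the box
\[
\mathcal B=\{0\le t\le3h,\ 1-3\delta\le X\le1\},
\]
and $\psi_l=y(t)z(X)$, where $y$ solves \eqref{eq:ode} with $b=b_l\ge0$. Up to a bounded factor independent of $l$, the function $\Phi_l$ is one of
\begin{equation}\label{eq:Gamma}
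(2\alpha'y'+\alpha''y)\,\tilde\alpha z+\alpha y\,\big(2s^2\tilde\alpha'z'+z\,(s\partial_X)^2\tilde\alpha\big),\qquad h^{-2}\alpha y\,\tilde\alpha z .
\end{equation}
Here $s=s(X)$ is smooth and positive on $[\frac12,1]$. By Lemma~\ref{lem:ode}(ii) and \eqref{eq:ode},
\[
|y^{(j)}|\lesssim h^{-j}(1+b_l)K^{1/4}e^{-b_l/20}\cA(y)\quad\text{on }[0,3h],\qquad j=0,1,2 .
\]
By \eqref{eq:demod} and Lemma~\ref{lem:ode}(i), both $z$ and $K^{-1}z'$ have the form $\sum_\pm e^{\pm iKX}z_\pm$ with
\[
|z_\pm|\lesssim\cA(z),\qquad|z_\pm'|\lesssim\delta^{-1}(1+b_l)\langle\delta(k_l-K)\rangle\cA(z).
\]
Note that $\delta^{-2}\le K/\delta=h^{-2}$. Therefore each function in \eqref{eq:Gamma} equals $\sum_\pm e^{\pm iKX}\Gamma_l^\pm(t,X)$, where $\Gamma_l^\pm$ vanishes for $t\ge3h$ and for $X\le1-3\delta$, and
\begin{equation}\label{eq:mixed}
|\partial_t\partial_X\Gamma_l^\pm|\lesssim h^{-3}\delta^{-1}K^{1/4}(1+b_l)^2e^{-b_l/20}\langle\delta(k_l-K)\rangle\,\cA_l .
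\end{equation}

For $\theta=(t',X')\in\mathcal B$ define
\[
e_\theta^\pm=e^{\pm iKX}\mathbf 1_{\mathcal B\cap\{t<t',\,X>X'\}},\qquad
w_\theta^\pm=\sum_lW(k_l)\,\overline{\partial_t\partial_X\Gamma_l^\pm(\theta)}\,\psi_l .
\]
Integrating $\partial_t\partial_X\Gamma_l^\pm$ from the two sides on which $\Gamma_l^\pm$ vanishes, we write the operator, up to the bounded factor, as
\[
-\sum_\pm\int_{\mathcal B}\langle\cdot,w_\theta^\pm\rangle\,e_\theta^\pm\,d\theta .
\]
We have $|\mathcal B|\lesssim h\delta$ and $\|e_\theta^\pm\|^2\lesssim h\delta$. Split the indices according to unit intervals of $k_l$ and of $b_l$. Then \eqref{eq:mixed} and Lemma~\ref{lem:amp} give
\[
\|w_\theta^\pm\|^2\lesssim h^{-6}\delta^{-2}K^{1/2}\sum_{j\in\mathbb Z}\langle\delta j\rangle^{-6}\sum_{\beta=1}^\infty\beta^6e^{-\beta/10}\lesssim h^{-6}\delta^{-3}K^{1/2}.
\]
The trace norm is thus $\lesssim(h\delta)^{3/2}h^{-3}\delta^{-3/2}K^{1/4}=\delta^{-3/4}K$. \qed

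\subsection{Splitting of the wave field}
We now split a wave in the resonator into two parts, each of which sees only one aperture.

\begin{prop}\label{prop:split}
Let $0<\delta\le1/20$ and $K\ge K_0(\delta)$. There is an operator $V_K\ge0$ on $L^2(R)$ with
\[
\tr V_K\lesssim\delta^{-3/4}K
\]
and the following property. Let $\eps\le\delta$ and $k\in[K,K+3/\delta]$. Let $u\in H^2(R)$ satisfy $\Delta u+k^2u=0$ and the boundary condition on the wall. Then $u=u_A+u_B$, where $u_A,u_B\in H^2(R)$ satisfy the boundary condition on the wall, $u_A=0$ near $\overline B$, $u_B=0$ near $\overline A$, and
\begin{equation}\label{eq:split}
|\langle(\Delta+k^2)u_A,\varphi\rangle|=|\langle(\Delta+k^2)u_B,\varphi\rangle|\le\|V_K^{1/2}u\|\,\|V_K^{1/2}\varphi\|,\qquad\varphi\in L^2(R).
\end{equation}
\end{prop}
\pf Fix an even Schwartz function $\vartheta\ge0$ with $\vartheta(0)=1$ whose Fourier transform is supported in $[-1,1]$. Set
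\[
D_k(\zeta)=\frac{\vartheta(\delta(\zeta-k))+\vartheta(\delta(\zeta+k))}{1+\vartheta(2\delta k)},\qquad
F_k(\zeta)=\frac{1-D_k(\zeta)}{\zeta^2-k^2},
\]
and let $D=D_k(\sqrt{H_R})$ and $F=F_k(\sqrt{H_R})$. The function $F_k$ is even, entire of exponential type at most $\delta$, and integrable on $\mathbb R$. So $F$ is a superposition of the operators $\cos(t\sqrt{H_R})$ with $|t|\le\delta$. By finite speed of propagation, it enlarges supports by at most $\delta$.

The function $v=(1-\chi_A-\chi_B)u$ lies in the domain of $H_R$, and
\[
(H_R-k^2)v=C_Au+C_Bu,\qquad v=Dv+FC_Au+FC_Bu .
\]
Define
\[
u_B=\chi_Bu+FC_Bu+(1-\chi_A)P_ADv+\chi_BP_BDv,\qquad u_A=u-u_B .
\]
All terms of $u_B$ except the first lie in the domain of $H_R$. Near $\overline A$ every term vanishes. Near $\overline B$ we have $u_B=u+FC_Bu+Dv=u+v-FC_Au=u$.

We apply $-\Delta-k^2$ to $u_B$. The terms $\chi_Bu$, $FC_Bu$ and $P_ADv$ give together
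\[
-C_Bu+(1-D)C_Bu+P_AD(C_Au+C_Bu)=P_ADC_Au-P_BDC_Bu .
\]
Adding the remaining terms and using \eqref{eq:anti}, we obtain $(-\Delta-k^2)u_B=T(k)u$, where $T=T_A-T_B$,
\[
T_A(k)=-(C_AP_AD)^*+\big[C_A-\chi_A(H_R-k^2)\big]P_AD\,(1-\chi_A-\chi_B),
\]
and $T_B$ is given by the same formula with $A$ and $B$ exchanged. Thus each cutoff meets only the modes that are dark at its own aperture.

For $\zeta\ge0$, the functions $D_k(\zeta)$ and $h^2(\zeta^2-k^2)D_k(\zeta)$ are $\lesssim W(\zeta)$ in modulus, and so are their $k$-derivatives multiplied by $\delta^{-1}$. Lemma~\ref{lem:trace} therefore gives
\[
\|T(k)\|_1+\delta^{-1}\|T'(k)\|_1\lesssim\delta^{-3/4}K .
\]
Put
\[
V_K=|T(K)|+|T(K)^*|+\int_K^{K+3/\delta}\big(|T'(k)|+|T'(k)^*|\big)\,dk .
\]
This operator has the stated trace. For any bounded $S$, the polar decomposition gives $|\langle Su,\varphi\rangle|^2\le\langle|S|u,u\rangle\langle|S^*|\varphi,\varphi\rangle$. Applying this to the terms of $T(k)=T(K)+\int_K^kT'$ and using the Cauchy--Schwarz inequality yields \eqref{eq:split}. \qed

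\section{Resonances of finite parts of the crystal}\label{sec:finite}
\subsection{The decoupling condition}
For $p\in\mathbb Z^2$ and an integer $r\ge1$, let $\Omega_r(p)=\bigcup_{|q-p|\le r}M_q$. This is a bounded Lipschitz domain. Its \emph{boundary resonators} are those with only one open aperture. Each of them belongs to some $M_q$ with $|q-p|=r$, and to no $M_q$ with $|q-p|<r$.

Let $\Delta_r$ be the Laplacian on $\Omega_r(p)$ with the chosen boundary condition. Let $\Sigma_r(p)$ be the spectrum of $n^{-1/2}(-\Delta_r)n^{-1/2}$, and let $G_r(p;\lambda)=(-\Delta_r-\lambda n)^{-1}$. These depend only on the $\omega_q$ with $|q-p|\le r+1$, and
\begin{equation}\label{eq:Gdist}
\|G_r(p;\lambda)\|\le\dist(\lambda,\Sigma_r(p))^{-1}.
\end{equation}
Norms of expressions containing $G_r$ are taken to be $+\infty$ on $\Sigma_r(p)$.

Let $\gamma>0$. We call $\lambda_0>0$ \emph{$\gamma$-decoupled} if there are an open interval $I_0\ni\lambda_0$ with compact closure in $(0,\infty)$, a constant $C_1$, random local norms $\xi_p$, and random variables $\tau_r(p;\lambda)\in[0,\infty]$ with the following properties.
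\begin{itemize}
\item[(D1)] $C_1^{-1}\|u\|_{L^2(M_p)}\le\xi_p(u)\le C_1\|u\|_{L^2(M_p)}$.
\item[(D2)] $\tau_r(p;\lambda)$ is a Borel function of $\lambda$ and $(\omega_{p+q})_{|q|\le r+1}$, the same for all $p$. It is continuous in $\lambda\in I_0$ and is at most $C_1r(1+\|G_r(p;\lambda)\|)$.
\item[(D3)] If $\lambda\in I_0$ and $\tau_r(p;\lambda)<\infty$, every solution of \eqref{eq:helm} satisfies
\[
\max_{|q-p|<r}\xi_q(u)\le\tau_r(p;\lambda)\max_{|q-p|=r}\xi_q(u).
\]
\item[(D4)] $\PP\big(\tau_r(p;\lambda_0)>s\big)\le\gamma r^5/s$ for all $s>0$ and $r\ge1$.
\end{itemize}
The constant $C_1$ may grow arbitrarily with $\lambda_0$. Only $\gamma$ has to be uniformly small.

Adding $t$ to all the $\omega_q$ multiplies $n$ by $e^t$. We average in this direction, which we denote by $\mathbf 1=(1,\dots,1)$.

\begin{lem}\label{lem:avg}
Let $\mathcal E$ be a Borel subset of the cube $[0,\ln2]^N$. Suppose that
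$|\{t\in[0,\eta]:\omega+t\mathbf 1\in\mathcal E\}|\le\beta\eta$
for every $\omega$ in the cube. Then $\PP(\mathcal E)\le\beta(1+\eta N\|\rho\|_{BV})$.
\end{lem}
\pf The hypothesis extends to all $\omega\in\mathbb R^N$, by moving to the first point of the segment that lies in the cube. By mollification we may assume that $\rho$ is smooth. With $\rho_N$ the product density,
\[
\PP(\mathcal E)=\frac1\eta\int\!\!\int_0^\eta(\rho_N\mathbf 1_{\mathcal E})(\omega+t\mathbf 1)\,dt\,d\omega\le\beta\int\sup_{0\le t\le\eta}\rho_N(\omega+t\mathbf 1)\,d\omega .
\]
The last integral is at most $1+\eta\|\mathbf 1\cdot\nabla\rho_N\|_{L^1}\le1+\eta N\|\rho'\|_{L^1}$. \qed

The first application is an estimate of Wegner type \cite{wegner}.

\begin{lem}\label{lem:wegner}
The number of points of $\Sigma_r(p)$ below $E$, with multiplicity, is at most $C(E)r^2$. For $\lambda$ in a compact interval of $(0,\infty)$ and all $\eta>0$,
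\[
\PP\big(\dist(\lambda,\Sigma_r(p))\le\eta\big)\le Cr^4\eta ,
\]
where $C$ depends on the interval, on $\rho$ and on $\Omega$. In the Dirichlet case neither constant depends on $\Omega$.
\end{lem}
\pf In the Dirichlet case, the count follows by enclosing $\Omega_r(p)$ in a square. In the Neumann case, suppose $u$ is orthogonal to the first $j$ Neumann eigenfunctions of every $M_q\subset\Omega_r(p)$. The $M_q$ overlap at most twice, so $\|u\|^2\le2E_{j+1}^{-1}\|\nabla u\|^2$, where $E_{j+1}\to\infty$ is the next eigenvalue of $M_0$. The count follows from the min-max principle.

For the second claim we may assume $\eta\le\lambda/2$. Along $\omega+t\mathbf 1$, $0\le t\le1$, each eigenvalue is multiplied by $e^{-t}$. It lies within $\eta$ of $\lambda$ on a set of $t$ of measure at most $4\eta/\lambda$, and only the eigenvalues below $5\lambda$ matter. Apply Lemma~\ref{lem:avg} with $N=(2r+3)^2$. \qed

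\subsection{Decoupling at high frequencies}
The next proof uses a weak $L^1$ bound for resolvents between Hilbert--Schmidt factors. Bounds of this kind were brought into continuum localization in \cite{aenss}. We prove the version needed here directly.

\begin{prop}\label{prop:high}
For every $\gamma\in(0,1]$ there is $\delta=\delta(\gamma)>0$, and for every $\rho$ there is $\lambda_*=\lambda_*(\gamma,\rho)$, with the following property. In every crystal with $\eps\le\delta$, and for both boundary conditions, every $\lambda_0\ge\lambda_*$ is $\gamma$-decoupled.
\end{prop}
\pf Let $\delta\le1/20$ and let $\lambda_0$ be large. To a resonator on which $n=n_R$ we assign
\[
K=\delta^{-1}\big(\lfloor\delta\sqrt{\lambda_0n_R}\rfloor-1\big)\ge K_0(\delta).
\]
If $I_0$ is short enough, then $\sqrt{\lambda n_R}\in[K,K+3/\delta]$ for all $\lambda\in I_0$. Let $V$ be the direct sum of the operators $V_K$ over the resonators, extended by zero on the hubs. Let $\mathbf V=V+c_*$, where the constant $c_*\in(0,1]$ is chosen below. Define
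\[
\xi_q(u)=\|\mathbf V^{1/2}(\mathbf 1_{M_q}u)\|,\qquad
\tau_r(p;\lambda)=\sqrt{8r}\,\big\|\mathbf V^{1/2}G_r(p;\lambda)\mathbf V^{1/2}\big\| .
\]
Properties (D1) and (D2) are immediate.

To prove (D3), let $u$ be a solution. On each boundary resonator replace $u$ by $u_A$ if the open aperture is $A$, and by $u_B$ if it is $B$. The resulting function $w$ agrees with $u$ near the open apertures and vanishes near the closed ones. Hence $w\in H^2(\Omega_r(p))$ satisfies the boundary condition and lies in the domain of $\Delta_r$. There are $8r$ sites with $|q-p|=r$, so \eqref{eq:split} gives
\[
|\langle(-\Delta_r-\lambda n)w,\varphi\rangle|\le\sqrt{8r}\max_{|q-p|=r}\xi_q(u)\,\|\mathbf V^{1/2}\varphi\| .
\]
Thus $\|\mathbf V^{1/2}w\|\le\tau_r\max_{|q-p|=r}\xi_q(u)$. Since $w=u$ on $M_q$ for $|q-p|<r$, this proves (D3).

In (D4) we may assume $s\ge\gamma r^5$. Then $s'=s/\sqrt{8r}\ge\gamma/3$. Let $\eta=(\delta\sqrt{\lambda_0})^{-1}$, and take $\lambda_*$ so large that $\eta\le1$ and $\eta\|\rho\|_{BV}\le1$. Fix $\omega$ in the cube, and consider those $t\in[0,\eta]$ for which $\omega+t\mathbf 1$ stays in the cube. Each $\delta\sqrt{\lambda_0n_R}$ varies by less than $1$, so each $K$ takes at most two values. Adding the two corresponding operators, we find $V^\sharp$ on $\Omega_r(p)$, independent of $t$, such that
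\[
V\le V^\sharp,\qquad\|V^\sharp\|\lesssim\delta^{-3/4}\sqrt{\lambda_0},\qquad\tr V^\sharp\lesssim r^2\delta^{-3/4}\sqrt{\lambda_0}.
\]
Put $\mathbf V^\sharp=V^\sharp+c_*$, and let $n$ be the medium at $t=0$. Replacing $\mathbf V$ by $\mathbf V^\sharp$ can only increase $\tau_r$.

Suppose that $\tau_r(p;\lambda_0)>s$ at $\omega+t\mathbf 1$, and let $E=\lambda_0e^t\le3\lambda_0$. Either $-\Delta_r-En$ is not invertible, or the compact self-adjoint operator $(\mathbf V^\sharp)^{1/2}(-\Delta_r-En)^{-1}(\mathbf V^\sharp)^{1/2}$ has an eigenvalue of modulus greater than $s'$. In both cases $-\Delta_r+\kappa\mathbf V^\sharp-En$ has a kernel for some real $\kappa$ with $|\kappa|<1/s'$. By the min-max principle,
\[
E\in\bigcup_{j\le N_*}[E_j^-,E_j^+],
\]
where $E_j^\pm$ are the ordered eigenvalues of $n^{-1/2}(-\Delta_r\pm\mathbf V^\sharp/s')n^{-1/2}$, and $N_*$ is the number of $j$ with $E_j^-\le3\lambda_0$.

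By Lemma~\ref{lem:wegner}, $N_*\le C_*r^2$ with $C_*\ge1$ independent of $r$, $s$, $\omega$ and $c_*$. Choose $c_*=1/C_*$. Use the first $N_*$ eigenfunctions of the lower operator as trial functions in Ky Fan's principle for the upper one. Since $n\ge1$, this gives
\[
\sum_{j\le N_*}(E_j^+-E_j^-)\le\frac2{s'}\big(\tr V^\sharp+c_*N_*\big)\lesssim\frac{r^{5/2}\delta^{-3/4}\sqrt{\lambda_0}}s .
\]
As $dt\le dE/\lambda_0$, the hypothesis of Lemma~\ref{lem:avg} holds with $\beta\lesssim r^{5/2}\delta^{1/4}/s$. Therefore
\[
\PP\big(\tau_r(p;\lambda_0)>s\big)\lesssim\delta^{1/4}r^{9/2}/s
\]
with an absolute constant, and it remains to choose $\delta$ small. \qed

\subsection{Decoupling by subwavelength apertures}
On a bounded frequency range the apertures can be made much smaller than the wavelength, as in \cite{lz}. A cruder argument then suffices.

\begin{prop}\label{prop:low}
Let $\gamma>0$, $0<\lambda_-<\lambda_+$ and $\rho$ be given. There is $\eps_1>0$ such that, in every crystal with $\eps\le\eps_1$ and the Dirichlet condition, every $\lambda_0\in[\lambda_-,\lambda_+]$ is $\gamma$-decoupled.
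\end{prop}
\pf Take $I_0=(\lambda_-/2,2\lambda_+)$ and $\xi_q(u)=\|u\|_{L^2(M_q)}$. The constants below depend only on $\lambda_\pm$ and $\rho$. On any planar open set, the kernel of the Dirichlet resolvent $(1-\Delta)^{-1}$ is dominated by the free kernel, which is square integrable. Hence
\begin{equation}\label{eq:sup}
\|g\|_\infty+\|\nabla g\|_2\le C(\|g\|_2+\|\Delta g\|_2)\qquad\text{if }g\in H_0^1,\ \Delta g\in L^2 .
\end{equation}

Let $u$ be a solution. Let $N_q$ be the part of the four resonators of $M_q$ within distance $1/2$ of the apertures leading into $O_q$. Take two nested cutoffs on $M_q$ that equal $1$ on $O_q\cup N_q$ and vanish near the other apertures. They can be chosen as fixed functions of $x_1$ on each resonator. Caccioppoli's inequality with the outer cutoff, followed by \eqref{eq:sup} for $u$ times the inner one, gives
\begin{equation}\label{eq:local}
\|u\|_{L^\infty(N_q)}+\|\nabla u\|_{L^2(N_q)}\le C\xi_q(u).
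\end{equation}

On each boundary resonator let $\chi$ be a logarithmic cutoff. It equals $1$ within distance $2\eps$ of the point $(0,0)$ or of the points $(\pm2,0)$, according as the open aperture is $A$ or $B$. It vanishes at distance greater than $1/4$ from them, and $\|\nabla\chi\|_2\le C|\ln\eps|^{-1/2}$ on the resonator. Put $\chi=1$ on the rest of $\Omega_r(p)$, so that $\chi u\in H_0^1(\Omega_r(p))$. For $f\in L^2$ and $g=G_r(p;\lambda)f$, testing \eqref{eq:helm} with $\chi g$ gives
\[
\int\chi uf=\int\big(\nabla(\chi u)\cdot\nabla g-\lambda n\chi ug\big)=\int\nabla\chi\cdot(u\nabla g-g\nabla u).
\]
There are $O(r)$ boundary resonators. By \eqref{eq:sup} and \eqref{eq:local},
\[
\|\chi u\|_2\le\tau_r\max_{|q-p|=r}\xi_q(u),\qquad\tau_r:=Cr|\ln\eps|^{-1/2}\big(1+\|G_r(p;\lambda)\|\big).
\]
This proves (D1)--(D3). By \eqref{eq:Gdist} and Lemma~\ref{lem:wegner}, $\PP(\tau_r>s)\le C|\ln\eps|^{-1/2}r^5/s$, which is (D4) for small $\eps$. \qed

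\section{Anderson localization for the crystal}\label{sec:loc}
\subsection{Decay of the solutions}
We follow the multiscale analysis of Fr\"ohlich and Spencer \cite{fs}, in the two-box form of von Dreifus and Klein \cite{vdk} and with the radial descent of \cite{cs}. We give the details because the starting scale must not depend on the frequency.

\begin{prop}\label{prop:msa}
There is an absolute $\gamma_0\in(0,1]$ such that every $\gamma_0$-decoupled $\lambda_0$ lies in an open interval $I$ with the following property. Almost surely, for all $\lambda\in I$, every solution of \eqref{eq:helm} for which $\|u\|_{L^2(M_p)}$ is polynomially bounded satisfies \eqref{eq:decay}.
\end{prop}
\pf Let $L_0$ be a large absolute integer and $L_{m+1}=\lfloor L_m^{3/2}\rfloor$. In the step from $m$ to $m+1$ we write $\ell=L_m$ and $L=L_{m+1}$. At a given $\lambda\in I_0$, call $p$ \emph{$0$-bad} if $\tau_{L_0}(p;\lambda)>e^{-2L_0}$. Call it \emph{$(m+1)$-bad} if at least one of the following holds:
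\begin{itemize}
\item[(a)] $\tau_r(p;\lambda)>e^{\sqrt\ell}$ for some $1\le r\le L$;
\item[(b)] there are four $m$-bad sites $q$ with $|q-p|\le L-\ell$ whose mutual distances exceed $3\ell$.
\end{itemize}
A site that is not $m$-bad is $m$-good. Being $m$-bad depends only on the $\omega_q$ with $|q-p|\le L_m+1$. It is an open condition on $\lambda$, so the events below are measurable.

\medskip\noindent\emph{Step 1. Good sites.} We claim that at an $m$-good site every solution satisfies
\begin{equation}\label{eq:good}
\xi_p\le e^{-\kappa_mL_m}\max_{|q-p|\le L_m}\xi_q,\qquad1\le\kappa_m\le2 .
\end{equation}
For $m=0$ this is (D3), with $\kappa_0=2$. Let $p$ be $(m+1)$-good, and put $f(r)=\max_{|q-p|\le r}\xi_q$. Call $r\in[1,L-\ell]$ free if all sites with $|q-p|=r$ are $m$-good. Since (b) fails, at most $3(6\ell+1)$ radii are not free. Since (a) fails, (D3) and \eqref{eq:good} give
\[
f(r-1)\le e^{\sqrt\ell-\kappa_m\ell}f(r+\ell)\qquad\text{for free }r .
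\]
Choosing free radii greedily with spacing at least $\ell+1$, we can apply this at least $(L-20\ell)/(\ell+1)$ times in succession. So \eqref{eq:good} holds at level $m+1$ with
\[
\kappa_{m+1}=\frac{(\kappa_m\ell-\sqrt\ell)(L-20\ell)}{(\ell+1)L}\ge\kappa_m-C\ell^{-1/2}.
\]
For large $L_0$ all the $\kappa_m$ are at least $1$.

\medskip\noindent\emph{Step 2. Probabilities.} For an open interval $I$ with $\lambda_0\in I\subset I_0$, let
\[
\pi_m=\sup_{|p-p'|>3L_m}\PP(\text{$p$ and $p'$ are both $m$-bad at some }\lambda\in I).
\]
Define $\pi_m'$ in the same way with $|p-p'|>3L_{m+1}$, for the event that both sites satisfy (a) at some $\lambda\in I$. The four sites in (b) form two independent pairs, so
\begin{equation}\label{eq:rec}
\pi_{m+1}\le\pi_m'+2(2L+1)^8\pi_m^2 .
\end{equation}
We claim that $I$ can be chosen so that
\begin{equation}\label{eq:start}
\pi_0\le L_0^{-30},\qquad\pi_m'\le\tfrac12L_{m+1}^{-30}\quad\text{for all }m\ge0 .
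\end{equation}

Consider large $m$ first. By (D2) and \eqref{eq:Gdist}, condition (a) puts $\lambda$ within $CLe^{-\sqrt\ell}$ of $\Sigma_r(p)$ for some $r\le L$. Condition on the variables near $p'$. Apply Lemma~\ref{lem:wegner} at each of the $O(L^2)$ points of $\Sigma_{r'}(p')$ near $I_0$, and sum over $r,r'\le L$. This gives $\pi_m'\le CL^9e^{-\sqrt\ell}$, with $C$ independent of $m$ and $I$. Hence \eqref{eq:start} holds for $m\ge m_1$, where $m_1$ may depend on $\lambda_0$ but not on $I$.

Finitely many conditions remain. As $I$ shrinks to $\lambda_0$, continuity in $\lambda$ and (D4) give
\[
\limsup\pi_m'\le\gamma_0L^6e^{-\sqrt\ell},\qquad\limsup\pi_0\le\gamma_0L_0^5e^{2L_0}.
\]
Fix $L_0$ so large that $L^6e^{-\sqrt\ell}\le\frac14L^{-30}$ at every step. Then fix $\gamma_0=\frac12L_0^{-35}e^{-2L_0}$. Both are absolute, and \eqref{eq:start} holds for a short enough $I$. Since $\ell^{-60}\le L^{-40}$, induction in \eqref{eq:rec} now gives $\pi_m\le L_m^{-30}$ for all $m$.

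\medskip\noindent\emph{Step 3. Conclusion.} By the Borel--Cantelli lemma, the following holds almost surely for every $p_0$ and all sufficiently large $m$. At each $\lambda\in I$, either $p_0$ is $m$-good, or all $q$ with $3L_m<|q-p_0|\le9L_{m+1}$ are $m$-good.

Let $u\ne0$ be a polynomially bounded solution, and choose $p_0$ with $\xi_{p_0}(u)>0$. By \eqref{eq:good}, $p_0$ is $m$-bad for all large $m$, so the second alternative holds. For a distant site $p$, put $r=|p-p_0|$ and choose $m$ with $6L_m\le r<6L_{m+1}$. Starting at $p$, we can iterate \eqref{eq:good} $\lfloor r/(2L_m)\rfloor\ge r/(3L_m)$ times without leaving the good region. Thus $\xi_p(u)$ is at most $e^{-r/3}$ times a polynomial in $r$, and \eqref{eq:decay} follows from (D1). \qed

\subsection{Pure point spectrum}
We use the following form of the expansion in generalized eigenfunctions \cite{psw}. Let $H\ge0$ be self-adjoint in an $L^2$ space, and let $T\ge1$ be a multiplication operator such that $T^{-1}(H+1)^{-1}$ is Hilbert--Schmidt. Then there is a measure with the same null sets as the spectral resolution of $H$, for almost every $\lambda$ of which there is $u\ne0$ with $T^{-1}u\in L^2$ and
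\[
\langle u,(H-\lambda)\varphi\rangle=0\quad\text{for all $\varphi$ in the domain of $H$ with }T\varphi,\ TH\varphi\in L^2 .
\]

This applies to $H_\omega$ with $T=1+x_1^2+x_2^2$, because $(H_\omega+1)^{-1}$ maps $L^2(\Omega)$ into $H^2(\Omega)\subset L^\infty(\Omega)$ and $T^{-1}\in L^2$. By elliptic regularity, the functions $u$ are polynomially bounded solutions of \eqref{eq:helm}. For $\lambda$ in an interval $I$ from Proposition~\ref{prop:msa}, they satisfy \eqref{eq:decay} and so are eigenfunctions. The spectral measure on $I$ is therefore carried by the countable set of eigenvalues. Proposition~\ref{prop:msa} also applies to every eigenfunction. Covering by countably many intervals, we conclude that
\begin{equation}\label{eq:crit}
\text{localization holds in any set consisting of $\gamma_0$-decoupled points.}
\end{equation}

\begin{thm}\label{thm:high}
There is an absolute $\eps_0>0$ with the following property. For every density $\rho$ of bounded variation supported in $[0,\ln2]$ there is $\lambda_*$ such that, in every crystal with $\eps\le\eps_0$ and for both the Dirichlet and the Neumann condition, localization holds in $[\lambda_*,\infty)$. Almost surely the spectrum of $H_\omega$ contains a half-line, in which the eigenvalues are therefore dense.
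\end{thm}
\pf Take $\eps_0=\delta(\gamma_0)$ and $\lambda_*=\lambda_*(\gamma_0,\rho)$ from Proposition~\ref{prop:high}, and apply \eqref{eq:crit}.

Since $\rho$ has bounded variation, the support of the law of $e^{\omega_0}$ contains an interval $[t_1,t_2]$ with $t_1<t_2$. Almost surely, for each $t\in[t_1,t_2]$, there are arbitrarily large boxes on which $n$ is arbitrarily close to $t$. Translating compactly supported Weyl sequences into these boxes shows that the spectrum of $H_\omega$ contains $t^{-1}S$, where $S$ is the spectrum of $-\Delta$ on $\Omega$. A fixed bump function times $e^{ikx_1}$ shows that $\dist(k^2,S)\le Ck$ for large $k$. So $S$ meets $[t_1\lambda,t_2\lambda]$ for every large $\lambda$, and every such $\lambda$ is in the spectrum of $H_\omega$. \qed

\begin{thm}\label{thm:all}
For every density $\rho$ of bounded variation supported in $[0,\ln2]$ there is $\eps_1>0$ with the following property. In every crystal with $\eps\le\eps_1$ and the Dirichlet condition, $H_\omega$ almost surely has pure point spectrum, and all its eigenfunctions satisfy \eqref{eq:decay}.
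\end{thm}
\pf A function in $H_0^1(\Omega)$, extended by zero, vanishes on a fixed elliptic arc in each period cell. By Friedrichs' inequality, $H_\omega\ge\lambda_-$ for an absolute $\lambda_->0$. The threshold $\lambda_*$ of Theorem~\ref{thm:high} does not depend on the crystal, and we may assume $\lambda_*>\lambda_-$. Apply Proposition~\ref{prop:low} with $\gamma=\gamma_0$ on $[\lambda_-,\lambda_*]$, and reduce $\eps_1$ so that $\eps_1\le\eps_0$. Every point of $[\lambda_-,\infty)$ is then $\gamma_0$-decoupled, and \eqref{eq:crit} applies. \qed

\begin{rmk}\rm
In the setting of Theorem~\ref{thm:all}, no wave escapes. Almost surely, every solution of $n\,\partial_t^2U=\Delta U$ with data in $H_0^1\times L^2$ satisfies
\[
\lim_{L\to\infty}\ \sup_{t\in\mathbb R}\int_{\Omega\cap\{|x|>L\}}\big(n|\partial_tU|^2+|\nabla U|^2\big)\,dx=0 .
\]
This is clear for finite sums of eigenmodes. Such sums are dense in the energy space, and the energy is conserved.
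\end{rmk}

\begin{rmk}\rm
The proof depends on the shape of the resonators, so it does not establish the prediction of \cite{aalr,jss} for general planar media. For the Neumann condition we make no claim below $\lambda_*$.
\end{rmk}

\appendix
\section{Estimates for the Mathieu functions}
We prove Lemma~\ref{lem:ode}. Write $\cA=\cA(y)$.

\medskip\noindent(i) In the variable $X$ we have $m:=s^2=X(2\pm X)\in[X,3X]$, and \eqref{eq:ode} becomes
\[
Y''+QY=0,\qquad Q=k^2-\frac{kb}m+\frac{3(m')^2}{16m^2}-\frac{m''}{4m}.
\]
Let $X_*=C_0(1+|b|)/k$ with a large absolute $C_0\ge1$. For large $k$ we have $X_*\le\frac12$. On $[X_*,1]$ we have $|Q-k^2|\le k^2/2$, and
\[
\int_{X_*}^1|Q'|\lesssim k|b|X_*^{-1}+X_*^{-2}\lesssim k^2 .
\]
Since $((Y')^2+QY^2)'=Q'Y^2$, Gronwall's inequality gives
\begin{equation}\label{eq:adiab}
Y^2+k^{-2}(Y')^2\asymp\cA^2\quad\text{on }[X_*,1].
\end{equation}
Direct differentiation gives
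\[
Y_\pm'=\pm i(k-K)Y_\pm\mp\frac{Q-k^2}{2ik}\,Ye^{\mp iKX}.
\]
On $[\frac12,1]$ we have $|Q-k^2|\lesssim1+k|b|$, and (i) follows.

\medskip\noindent(iii) Put $\sigma=\sqrt k\,t$ and $\tilde s(\sigma)=\sqrt k\,s(t)$, and denote $\sigma$-derivatives by dots. Then $\tilde s$ is increasing, $\sigma/2\le\tilde s\le2\sigma$, and
\[
\ddot y=(b-\tilde s^2)y .
\]
As $y(0)\dot y(0)=0$, we may change the sign of $y$ so that $y(0),\dot y(0)\ge0$. Both $y$ and $\dot y$ are then nonnegative and nondecreasing as long as $\tilde s^2\le b$.

Let $\sigma_b=\sqrt b/4\ge4$. It lies in the range of $\sigma$ because $b\le3k$. On $[0,\sigma_b]$ we have $\ddot y\ge\kappa^2y$ with $\kappa=\sqrt b/2\ge1$. Hence $e^{-\kappa\sigma}(\dot y+\kappa y)$ is nondecreasing there, and
\[
\dot y(\sigma_b)\ge(\dot y+\kappa^2y)(\sigma_b-1)\ge e^{\kappa(\sigma_b-2)}(\dot y+\kappa y)(1)\ge e^{b/16}\max_{[0,1]}(y+\dot y).
\]
This is (iii).

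\medskip\noindent(ii) Let $\sigma_*$ correspond to $X_*$. Then $\tilde s(\sigma_*)^2=km(X_*)$ exceeds $b$ and is comparable to $1+b$. From $y=m^{-1/4}Y$ and \eqref{eq:adiab},
\[
|y(\sigma_*)|\lesssim k^{1/4}(1+b)^{-1/4}\cA,\qquad|\dot y(\sigma_*)|\lesssim k^{1/4}(1+b)^{1/4}\cA .
\]
If $b\le256$, then $\sigma_*\lesssim1$, and (ii) follows from Gronwall's inequality. If $b>256$, let $\sigma_0\in(\sigma_b,\sigma_*)$ be the turning point, at which $\tilde s^2=b$. The quantity $\mathcal F=\dot y^2+(\tilde s^2-b)y^2$ has derivative $2\tilde s\dot{\tilde s}y^2\ge0$. Therefore
\[
\dot y(\sigma_b)^2\le\dot y(\sigma_0)^2=\mathcal F(\sigma_0)\le\mathcal F(\sigma_*)\lesssim k^{1/2}(1+b)^{1/2}\cA^2 .
\]
Combining this with (iii) and $(1+b)^{1/4}e^{-b/16}\lesssim e^{-b/20}$ proves (ii). \qed

\end{document}
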